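\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\bb{\mathbb B}\def\one{\mathbf 1}
\def\eps{\varepsilon}\def\sd{\,\Delta\,}\def\bE{\mathbf E}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cJ{\mathcal J}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cQ{\mathcal Q}\def\cR{\mathcal R}
\def\cT{\mathcal T}\def\cV{\mathcal V}\def\bu{\bullet}
\def\dist{\operatorname{dist}}\def\avg{\operatorname{avg}}

\begin{document}

\title[Near equality for all radii]{Near equality in the Riesz-Sobolev inequality: the optimal bound for all radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $d\ge2$ we bound the deficit in the Riesz-Sobolev inequality from below by the squared distance to triples of homothetic ellipsoids, multiplied by an explicit function of the measures of the three sets. For every choice of measures this function is optimal up to a factor depending only on $d$. Quadratic stability of the Petty projection inequality is a limiting case.
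\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge2$, and let $\bb$ be the closed unit ball of $\R^d$. Let $\bE=(E_1,E_2,E_3)$ be a triple of subsets of $\R^d$ of positive, finite measure. Define $r_j$ by $|r_j\bb|=|E_j|$, put $\bE^\bu=(r_j\bb)_{1\le j\le3}$, and number the sets so that $r_1\le r_2\le r_3$. The Riesz-Sobolev inequality says that
\[
\cT(\bE):=\iint\one_{E_1}(x)\one_{E_2}(y)\one_{E_3}(-x-y)\,dx\,dy\le\cT(\bE^\bu).
\]
Set
\[
\cA(\bE)=\inf\,\max_j\frac{|E_j\sd(r_j\mathcal E+v_j)|}{|E_j|},
\]
where $\mathcal E$ ranges over centered ellipsoids of measure $|\bb|$ and $v_1+v_2+v_3=0$. In the strictly admissible case $r_3<r_1+r_2$, Burchard \cite{Bu} proved that equality holds exactly when $\cA(\bE)=0$.

Call $\bE$ $\tau$--admissible if $r_1+r_2-r_3\ge\tau r_3$. For fixed $\tau$, Christ \cite{C2} showed that near equality forces $\cA(\bE)$ to be small, building on his one-dimensional theorem \cite{C1}. In \cite{C3} he obtained the bound $\cT(\bE^\bu)-\cT(\bE)\ge c(d,\tau)|E_3|^2\cA(\bE)^2$, with an unspecified dependence on $\tau$. Frank and Lieb \cite{FL} proved a version for densities, also with radii in a compact range. Other estimates in which one factor is a fixed radial kernel are due to Carlen and Maggi \cite{CM}.

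We remove the parameter $\tau$ and determine the dependence on all three radii.

\begin{theorem}\label{main}
For each $d\ge2$ there is $c_d>0$ such that every triple $\bE$ as above satisfies
\begin{equation}\label{eq:main}
\cT(\bE^\bu)-\cT(\bE)\ge c_d\,\big(|E_1||E_2|-\cT(\bE^\bu)\big)\,\cA(\bE)^2 .
\end{equation}
Conversely, for any strictly admissible radii there are triples, with $\cA(\bE)$ positive and arbitrarily small, for which the reverse inequality holds with a constant depending only on $d$.
\end{theorem}

The factor $|E_1||E_2|-\cT(\bE^\bu)$ vanishes when $r_3\ge r_1+r_2$. It must, since there are then extremizers other than ellipsoids. Otherwise it is comparable to
\[
r_1^{(d-1)/2}\,r_3^{d-1}\,(r_1+r_2-r_3)^{(d+3)/2}.
\]

\begin{corollary}\label{cor:tau}
If $\bE$ is $\tau$--admissible and $\cT(\bE)\ge(1-\delta_0)\cT(\bE^\bu)$, then $\cA(\bE)\le C_d\,\tau^{-(d+3)/4}\delta_0^{1/2}$. Both exponents are optimal.
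\end{corollary}

Uniformity allows passage to degenerate limits. For a set $E$ of finite perimeter, with outer normal $\mathbf n$, let $\Pi^\circ E=\{x:\frac12\int_{\partial^*E}|x\cdot\mathbf n|\le1\}$.

\begin{corollary}\label{cor:petty}
If $E$ has finite perimeter and $|E|=|\bb|$, then
\[
\big(|\Pi^\circ\bb|/|\Pi^\circ E|\big)^{1/d}\ge1+c_d\inf_{\mathcal E,v}|E\sd(\mathcal E+v)|^2 .
\]
\end{corollary}

For convex bodies, B\"or\"oczky \cite{Bo} proved stability of this inequality of Petty in the Banach--Mazur distance, with an exponent of order $d$.

As in \cite{Bu} and \cite{C2}, we slice by parallel lines. Admissible triples of slices are nearly intervals, and their midpoints nearly solve an additive functional equation. The difficulty is that the margin of admissibility may be far smaller than the distance from $\bE$ to $\bE^\bu$, so that it is not evident which triples of slices are admissible. The main new step, Proposition~\ref{prop:adm}, settles this by averaging over directions a lower bound that is exact for balls.

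From \cite{C3} we take the use of a symmetrization flow and the idea of discarding the parts of the sets far from the boundaries of the balls. One truncation is modeled on \cite{FMP}. The derivation of a variance bound from the Pr\'ekopa--Leindler inequality is in the spirit of \cite{BL}. No earlier stability theorem is used. The proof is by contradiction and gives no value for $c_d$.

\section{Notations}

Let $n=d-1$, $(A_1,A_2,A_3)=(E_1,E_2,-E_3)$, and $B_j=r_j\bb$. A superscript $\bu$ means that a quantity is evaluated for $(B_1,B_2,B_3)$. Put
\[
\cM=|\{(x,y)\in A_1\times A_2:x+y\notin A_3\}|=|E_1||E_2|-\cT(\bE).
\]
We assume strict admissibility, and write $\cD=\cM-\cM^\bu\ge0$ and $\delta=\cD/\cM^\bu$. Then \eqref{eq:main} reads $\delta\gtrsim\cA^2$. Dilate so that $r_1+r_2=1$, and set
\[
a=r_1,\qquad h=1-r_3,\qquad\kappa=(h/a)^{1/2}.
\]
Thus $a\le\frac12$ and $\kappa\le1$. The modifications in \S4 may violate these two bounds by $o(1)$, which affects none of our estimates. Let
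\[
\mu_1(x)=|(A_2+x)\setminus A_3|,\quad\mu_2(y)=|(A_1+y)\setminus A_3|,\quad\mu_3=\one_{A_1}*\one_{A_2},
\]
and let $t_j$ be the value of $\mu_j^\bu$ on $\partial B_j$.

Write $\|f\|_*=\sup\{\int\varphi f:|\varphi|\le1,\ |\nabla\varphi|\le1\}$, and
\[
f_j=\one_{A_j/r_j}-\one_\bb,\quad\alpha=\max_j\|f_j\|_1,\quad\nu=\kappa^{-1}\|f_1-f_2\|_*,\quad N=\alpha+\nu^2.
\]
A \emph{symmetry} is a map $(A_j)\mapsto(TA_j+v_j)$ with $T$ linear, $|\det T|=1$ and $v_3=v_1+v_2$. Let $N_0$ be the infimum of $N$ over all symmetries. Then $\cA\lesssim N_0$. Let $\Sigma_\eps=\{x:||x|-1|\le\eps\}$.

Let $\Psi(s)=|s|^2$ for $|s|\le1$, and $\Psi(s)=2|s|-1$ otherwise. This function is convex, and $\Psi(2s)\le4\Psi(s)$. By Jensen's inequality, Poincar\'e's inequality on a ball or cube $Q$ holds in the form $\int_Q\Psi(u-\avg_Qu)\lesssim\int_Q\Psi(\operatorname{diam}(Q)\nabla u)$.

A \emph{near half-line} is a set $F\subset\R$ that differs from $(-\infty,0]$ by a bounded set. Its \emph{endpoint} is the number $w$ for which $F^\circ=(-\infty,w]$ satisfies $\int(\one_F-\one_{F^\circ})=0$. Put $\varrho(F)=\int_{F\sd F^\circ}|s-w|\,ds$. Then $|F\sd F^\circ|^2\le4\varrho(F)$, and for every $w'$,
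\begin{equation}\label{eq:moment}
\int_{F\sd(-\infty,w']}|s-w'|\,ds=\varrho(F)+\tfrac12(w-w')^2.
\end{equation}

For a unit vector $e$ and $\xi,\eta\in e^\perp$ with $|\xi|,|\eta|\le\frac1{10}$, put $x'=a\xi$, $y'=(1-a)\eta$ and $z'=x'+y'$. Let $X_1,X_2,X_3\subset\R$ be the slices of $A_1,A_2,A_3$ by the lines through $x',y',z'$ with direction $e$. Let $F_j=X_j\cup(-\infty,0]$, with endpoint $p_j$, and set
\[
u_j=p_j-p_j^\bu,\qquad p=p_3-p_2,\qquad g=p_1+p_2-p_3 .
\]
With $W_1(\xi)=u_1/a$, $W_2(\eta)=u_2/(1-a)$ and $W_3(z')=u_3$,
\begin{equation}\label{eq:zeta}
\zeta:=g-g^\bu=aW_1(\xi)+(1-a)W_2(\eta)-W_3(a\xi+(1-a)\eta).
\end{equation}
For $\phi(\xi)=(1-|\xi|^2)^{1/2}$ we have
\[
g^\bu=\big[\phi(z')-(r_3^2-|z'|^2)^{1/2}\big]-\big[\phi(z')-a\phi(\xi)-(1-a)\phi(\eta)\big],
\]
and hence
\begin{equation}\label{eq:g}
h-a|\xi-\eta|^2\le g^\bu\le1.1h-\tfrac15a|\xi-\eta|^2 .
\end{equation}
The upper bound requires only $|z'|\le\frac1{10}$ and $|\xi|,|\eta|\le1$. Call $(\xi,\eta)$ \emph{close} if $|\xi-\eta|\le\kappa/2$. For close pairs $g^\bu\ge\frac34h$.

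\section{Preparations}

\begin{lemma}
$t_1\asymp h\kappa^n$, $t_2\asymp t_3\asymp h(a\kappa)^n$, and $\cM^\bu\asymp h^2(a\kappa)^n$. Within distance $h/2$ of $\partial B_3$, $|\nabla\mu_3^\bu|\asymp t_3/h$.
\end{lemma}

\begin{proof}
As two balls are moved apart, the measure of their intersection decreases at a rate proportional to $H^n$. Here $H$ is the altitude, over the line of centers, of the triangle formed by the centers and a common boundary point. For $0<s<h$, Heron's formula shows that the triangle with sides $r_1,r_2,1-s$ has area $\asymp(as)^{1/2}$; this persists for $s\le3h/2$. It also shows that the triangle with sides $r_1-s,r_2,r_3$ has altitude $\asymp((h-s)/(a-s))^{1/2}$ over its first side, and that the one with sides $r_1,r_2-s,r_3$ has altitude $\asymp(a(h-s)/(r_2-s))^{1/2}$ over its second. Integrate in $s$, and use $\cM^\bu=\int_{\R^d\setminus B_3}\mu_3^\bu$.
\end{proof}

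\begin{lemma}\label{lem:exch}
Let $\gamma>0$. For $j=1,2$, delete from $A_j$ a set $S$ on which $\mu_j\ge t_j+\gamma$, or add a set $S$ on which $\mu_j\le t_j-\gamma$. For $j=3$, interchange deletion and addition. Then $\cD$ decreases by at least $\gamma|S|$. In particular $|S|\le\cD/\gamma$, and if $\gamma=t_j$ then $|S|\lesssim\delta hr_j^n$.
\end{lemma}

\begin{proof}
$\cM$ is affine in $\one_{A_j}$, with gradient $\mu_1$, $\mu_2$ or $-\mu_3$. The function $\cM^\bu$ is convex in $|A_j|$, with derivative $t_1$, $t_2$ or $-t_3$.
\end{proof}

Let $F,G$ be near half-lines with endpoints $w,w+p$. There is $\psi\ge0$ with
\begin{equation}\label{eq:psi}
|(F+t)\setminus G|=(t-p)_++\psi(t),\qquad|G\setminus(F+t)|=(p-t)_++\psi(t).
\end{equation}

\begin{lemma}\label{lem:1d}
Suppose that $X\subset\R$, $\int_X\psi\le\sigma^2$, $|[p-l,p]\setminus X|\le\sigma$, and $l>300\sigma$. Then $|F\sd F^\circ|+|G\sd G^\circ|\lesssim\sigma$. If also $|[p,p+l]\setminus X|\le\sigma$, then $\int_{F\sd F^\circ}\min(|s-w|,l)\,ds\lesssim\sigma^2$.
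\end{lemma}

\begin{proof}
We may take $w=p=0$ and $\sigma>0$. We have $\psi\le\sigma$ on $[-l,0]$ outside a set of measure $2\sigma$. So for $0\le s\le l-5\sigma$ there is $t\in[-5\sigma,0]$ with $\psi(t),\psi(t-s)\le\sigma$. Consequently $|G\sd(F+t)|\le7\sigma$ and
\[
|(F-s)\setminus F|\le|(F+t-s)\setminus G|+|G\setminus(F+t)|\le7\sigma.
\]
Let $L=112\sigma$, and let $\beta_k$ be the density of $F$ in $[kL,(k+1)L]$. Then
\[
\sum_k\beta_{k+1}(1-\beta_k)\le L^{-2}\int_0^{2L}|(F-s)\setminus F|\,ds\le\tfrac18 .
\]
Let $k_0$ be the least index with $\beta_{k_0}\le\frac12$. Inductively $\beta_k\le\frac14$ for $k>k_0$. Hence $\sum_{k>k_0}\beta_k\le\frac14$, and also $\sum_{k<k_0-1}(1-\beta_k)\le\frac14$. Thus $F$ is within $3L$ of a half-line, which gives the first conclusion.

It follows that each positive $s\in F$ has $s+t\notin G$ for a set of $t\in X\cap[-l,0]$ of measure at least $\min(s,l)-C\sigma$. Integrate in $s$ and use $\int_X\psi\le\sigma^2$. Negative $s\notin F$ are treated in the same way, using $t\in[0,l]$.
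\end{proof}

\begin{lemma}\label{lem:fe}
Fix $0<\rho<1$. Let $W_j$ be any bounded measurable functions, and define $\zeta$ by the right side of \eqref{eq:zeta}. Let $\bar W_j=W_j*\varphi_\kappa$, where $\varphi_\kappa$ is a standard radial mollifier of radius $\rho\kappa/8$. Let $Q^+$ be the $\rho\kappa/2$--neighborhood of $Q\subset\R^n$. Then for $j=1,2$,
\[
\int_Q\Psi(\nabla^2\bar W_j)+\Psi\Big(\frac{\nabla\bar W_1-\nabla\bar W_2}\kappa\Big)+\Psi\Big(\frac{W_j-\bar W_j}{\kappa^2}\Big)\lesssim_\rho\kappa^{-n}\iint\Psi(\zeta/h),
\]
the last integral being over close pairs in $Q^+\times Q^+$. The same holds with $|\cdot|$ in place of $\Psi$.
\end{lemma}

\begin{proof}
First let $U$ be the unit ball. We claim that there are affine functions $\lambda_1,\lambda_2$, with equal gradients, such that
\begin{equation}\label{eq:unit}
\int_U\Psi(W_j-\lambda_j)\lesssim\iint_{U\times U}\Psi(\zeta/a).
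\end{equation}
Let $\varphi\in C_c^\infty(U)$ have integral $1$. Put $v_j=-\int W_j\nabla\varphi$ and $T(\xi)=a^{-1}\int W_3(a\xi+(1-a)\eta)\varphi(\eta)\,d\eta$. By \eqref{eq:zeta} and integration by parts,
\[
T=W_1+\text{const}-\frac1a\int\zeta\varphi\,d\eta,\qquad\nabla T=v_2+\frac1{1-a}\int\zeta\nabla\varphi\,d\eta.
\]
The inequalities of Poincar\'e and Jensen give \eqref{eq:unit} for $j=1$, with $\nabla\lambda_1=v_2$. Since $1-a\gtrsim a$, the symmetric argument gives it for $j=2$, with $\nabla\lambda_2=v_1$. Finally $v_1-v_2=\int(W_2-\lambda_2)\nabla\varphi$, so the gradients may be made equal.

Rescale the claim to balls of radius $\rho\kappa/4$, and apply it to $W_j/\kappa^2$. Mollification reproduces affine functions, so the desired estimate holds on the concentric balls of half the radius. Sum over a cover of $Q$ with bounded overlap.
\end{proof}

The next lemma is a linearized form of the classical characterization of ellipsoids by the midpoints of parallel chords.

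\begin{lemma}\label{lem:rigid}
Let $w$ be a finite signed measure on $S^n$, and let $k\in\{0,1\}$. Suppose that for almost every $e$, the projection of $\operatorname{sgn}(x\cdot e)\,w$ to $e^\perp$ is a polynomial of degree $\le k$ on $\{|\xi|<\rho\}$, where $0<\rho<1$. Then $w$ is a sum of spherical harmonics of degree $\le k+1$.
\end{lemma}

\begin{proof}
By continuity the hypothesis holds for every $e$. It is preserved by weighted averages over $O(d)$, so it holds for each harmonic component $w_m$. Let $R_e$ be reflection in $e^\perp$. Near $e$, and hence everywhere by analyticity, $w_m-w_m\circ R_e$ is $x\cdot e$ times a polynomial of degree $\le k$. If $m>k+1$ it must vanish for all $e$, and so $w_m=0$.
\end{proof}

\section{Symmetrization and truncation}

We use the following fact from \cite[\S3]{C3}, which rests on \cite{BLL}: \emph{every triple of bounded sets is joined to its symmetrization by an $L^1$--continuous path of triples, along which the measures are constant and $\cT$ is nondecreasing.}

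From here through \S7 we consider a sequence of triples, whose index is suppressed, and we pass to subsequences freely. We may assume that $a\to a_\infty$ and $\kappa\to\kappa_\infty$. Constants may depend on these limits, and $o(\cdot)$ refers to the sequence.

\begin{proposition}\label{prop:red}
If \eqref{eq:main} fails for every $c_d>0$, then there are a sequence of triples and numbers $\eps\to0$ with these properties.
\begin{enumerate}
\item[(i)] $0<N\to0$ and $\delta=o(N^2)$.
\item[(ii)] $f_2$ and $f_3$ are supported in $\Sigma_\eps$, and so is $f_1$ if $a_\infty>0$. In all cases $A_1\subset CB_1$. If $\kappa_\infty=0$ then $A_1\subset(1+\eps)B_1$.
\item[(iii)] If $a_\infty=\kappa_\infty=0$, then $\mu_2\lesssim t_3$ on $A_2$ and $\mu_3\lesssim t_3$ off $A_3$.
\item[(iv)] $f_1$ is orthogonal to affine functions, and $f_2$ to harmonic polynomials of degree $\le2$.
\end{enumerate}
\end{proposition}

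\begin{proof}
Suppose that $\delta\ge cN_0^2$ whenever $N_0\le c$, for some $c>0$. A bounded triple with $N_0>c$ can be moved along the path until $N_0=c$, so it has $\delta\ge c^3\gtrsim\cA^2$. By approximation \eqref{eq:main} would hold in general. Hence there is a sequence with $0<N_0\to0$ and $\delta=o(N_0^2)$. After applying symmetries, $N\to0$.

We will alter $A_1,A_2$ by sets of relative measure $O(\kappa^2\sqrt\delta)$, and $A_3$ by a set of measure $O(\sqrt\delta)$. This will not increase $\cD$, and will change $h$ by a bounded factor. Such alterations change $\alpha$ and $\nu$ by $O(\sqrt\delta)$.

Once (ii) and (iii) hold, apply the symmetry that places the centroids of $A_1,A_2$ at $0$ and makes the inertia matrix of $A_2$ scalar. It moves points of each $A_j/r_j$ by $O(\alpha)$, and it translates $A_1/r_1$ relative to $A_2/r_2$ by $O(\kappa\nu)$. So (ii), (iii) and $N\to0$ persist, and (iv) holds. The original $N_0$ is $O(N+\sqrt\delta)$, which gives (i). It remains to describe the alterations. We let $\eps\to0$ sufficiently slowly, and enlarge it by constant factors when needed.

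\smallskip
\emph{The case $a_\infty>0$.} Here $\|\mu_j-\mu_j^\bu\|_\infty\lesssim\alpha$. If $\kappa_\infty>0$, then $|\mu_j^\bu-t_j|\gtrsim\eps$ off $r_j\Sigma_\eps$. Lemma~\ref{lem:exch}, with $\gamma\asymp\eps\ge\sqrt\delta$, allows us to replace each $A_j$ in turn by $B_j$ there.

If $\kappa_\infty=0$, then $t_j\to0$. Successively delete $\{\mu_1>2t_1\}$ from $A_1$, delete $\{\mu_2>2t_2\}$ from $A_2$, and add $\{\mu_3>2t_3\}$ to $A_3$. Now $A_j\subset(1+\eps)B_j$ for $j=1,2$, and $A_3\supset(1-\eps)B_3$. Hence $\mu_j=0$ on $(1-C\eps)B_j$ for $j=1,2$, and $\mu_3=0$ off $(1+C\eps)B_3$. Three more applications of Lemma~\ref{lem:exch} give (ii).

\smallskip
\emph{The case $a_\infty=0$: the set $A_1$.} Delete $\{\mu_1>2t_1\}$ from $A_1$. Since $\mu_1\ge\mu_1^\bu-C\alpha$, we now have $R:=\sup_{A_1}|x|\to0$. Fix a small $\theta>0$ and a smooth nonzero $\varphi:[-1,1]\to[0,1]$ supported in $[1-\theta,1]$. Let $\varphi_e(z)=\varphi(e\cdot z/|z|)$. Since $|\nabla\varphi_e|\le C_\theta/|z|$ is locally integrable, for $x\in A_1$
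\[
Ca\kappa^{d+1}\ge\mu_1(x)\ge\int_{A_2+x}\varphi_e-\int_{A_3}\varphi_e=x\cdot\int_\bb\nabla\varphi_e+\int_{A_2}\varphi_e-\int_{A_3}\varphi_e+o(R).
\]
With $m_0=\int_{S^n}\varphi_e$, we have $\int_\bb\nabla\varphi_e=m_1e$ where $m_1\ge(1-\theta)m_0$. The average over $e$ of $\int_{A_3}\varphi_e-\int_{A_2}\varphi_e$ is $m_0(r_3^d-r_2^d)/d\le m_0a$. Therefore
\[
(1-\theta)\avg_e\sup_{x\in A_1}x\cdot e\le a+C_\theta a\kappa^{d+1}+o(R).
\]
The convex hull of $A_1$ contains $(1-o(1))B_1$, so this bound on its mean width gives $R\lesssim a$. If $\kappa_\infty=0$, letting $\theta\to0$ slowly gives $R\le(1+o(1))a$.

\smallskip
\emph{The case $a_\infty=0$: the sets $A_2,A_3$.} Freeze $A_1$ and $t=t_3$. Then $\vartheta:=t/|A_1|\le\frac12+o(1)$. Define
\[
k_F=|A_1|^{-1}\one_{A_1}*\one_F,\qquad q(s)=\min(s/\vartheta,1)-s,\qquad\cQ(F)=\int q(k_F).
\]
Let $k_F^\bu$ and $\cQ^\bu(|F|)$ be the same objects with $A_1$ and $F$ symmetrized. The quantity $\mathcal H(F,G)=\cM(A_1,F,G)+t(|G|-|F|-\cQ^\bu(|F|))$ has the two expressions
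\begin{equation}\label{eq:H}
\begin{aligned}
\mathcal H(F,G)&=t\big(\cQ(F)-\cQ^\bu(|F|)\big)+|A_1|\int_{G\sd\{k_F>\vartheta\}}|k_F-\vartheta|\\
&=\cD(A_1,F,G)+|A_1|\int_{G^\bu\sd\{k_F^\bu>\vartheta\}}|k_F^\bu-\vartheta|,
\end{aligned}
\end{equation}
and $\mathcal H(A_2,A_3)=\cD$. Taking $G=\{k_F>\vartheta\}$ shows that $\cQ\ge\cQ^\bu$, as in \cite{C3}. The same inequality with $\frac12$ in place of $\vartheta$ gives, for every set $S$ of finite measure,
\begin{equation}\label{eq:iso}
\int\min(k_S,1-k_S)\gtrsim m(|S|),\qquad m(b):=\min(b,ab^{1-1/d}).
\end{equation}
For $|F|$ near $|\bb|$, the derivative of $\cQ^\bu$ is $t_2/t_3-1$, evaluated for the balls $B_1$, $F^\bu$, $\{k_F^\bu>\vartheta\}$. By Euler's relation $t_1|B_1|+t_2|B_2|-t_3|B_3|=2\cM^\bu$, its absolute value is at most $C_1a$.

Let $F_\lambda$ agree with $A_2$ where $D(y):=||y|-r_2|\le\lambda$, and with $B_2$ elsewhere. Put $S_\lambda=A_2\sd F_\lambda$ and $b(\lambda)=|S_\lambda|$. Call $\lambda$ \emph{good} if $\cQ(F_\lambda)\le\cQ(A_2)-(C_1+1)ab(\lambda)$. For good $\lambda$, \eqref{eq:H} gives $b(\lambda)\le\cD/(at)\lesssim\delta\kappa^2$.

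We claim that each of $[\eps,2\eps]$ and $[3\eps,4\eps]$ contains a good value. Pass from $A_2$ to $F_\lambda$. The integrand $q(k)$ is unchanged where $D\le\lambda-R$. Where $D>\lambda+R$ it drops to $0$ from at least $\frac12\min(k_{S_\lambda},1-k_{S_\lambda})$. In between it rises by at most $k_{A_2\sd B_2}$, because $q'\ge-1$ and $0\le q(s)\le1-s$. By \eqref{eq:iso},
\[
\cQ(F_\lambda)-\cQ(A_2)\le-c\,m(b(\lambda))+2\big(b(\lambda-2R)-b(\lambda+2R)\big).
\]
Suppose that one of the two intervals has no good value. Since $ab=o(m(b))$, throughout that interval $b(\lambda-2R)-b(\lambda+2R)\gtrsim m(b(\lambda+2R))$. In each step of length $4R$, $b^{1/d}$ then falls by $ca$ while $b\ge a^d$, and afterwards $b$ falls by a fixed factor. As $\eps/(a+\alpha^{1/d})\to\infty$, we get $b(\lambda-2R)=o(a^d)$ at the midpoint $\lambda$.

Thus $k_{A_2}=1-o(1)$ for $|z|<r_2-\lambda+R$, and there $q(k)=1-k$. Filling the part of $S_\lambda$, or of $S_{\lambda+2R}$, inside $B_2$ therefore lowers $\cQ$ by exactly its measure. Let $S,S'$ be the parts of these two sets outside $B_2$, and let $V=\int_{|z|>r_2+\lambda+R}\min(k_{A_2}/\vartheta,1)$. Deleting $S$ changes $\cQ$ by at most $|S|-V$, so $\lambda$ is good if $V\ge2|S|$. Otherwise $V=o(|A_1|)$, and deleting $S'$ changes $\cQ$ by at most
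\[
|S'|-\vartheta^{-1}\int_{k_{A_2}\le\vartheta}k_{S'}\le|S'|-\vartheta^{-1}|S'|(1-V/|A_1|)\le-\tfrac12|S'|.
\]
Then $\lambda+2R$ is good. This proves the claim.

Take $F=F_\lambda$ for a good $\lambda\in[3\eps,4\eps]$. The other interval shows that $b(2\eps)\lesssim\delta$. Define $G$ to be $A_3$ where $D\le\lambda-R$, to be $\{k_F>\vartheta\}$ on the ball $K$ inside this shell, and to be $A_3\cap\{k_F>\vartheta\}$ outside it. The first line of \eqref{eq:H} gives $\mathcal H(F,G)\le\cD$. The second line shows that the new deficit is at most $\cD$, and that the radii of $G^\bu$ and $\{k_F^\bu>\vartheta\}$ differ by $O(h\sqrt\delta)$. The latter radius is $r_3+O(\delta)$, and its gap is $\asymp h$ because $t$ is unchanged. Also
\[
|G\setminus A_3|\le|K\setminus A_3|\lesssim\cD/|A_1|+|K\cap\{k_{A_2}<\tfrac56\}|\lesssim\delta+b(2\eps)\lesssim\delta.
\]
Hence $|G\sd A_3|\lesssim\sqrt\delta$, and $(A_1,F,G)$ satisfies (ii).

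Finally, if $\kappa_\infty=0$, add $\{\mu_3>2t_3\}$ to the third set and then delete $\{\mu_2>2t_2\}$ from the second. This gives (iii) and preserves (ii).
\end{proof}

\section{Admissibility of slices}

Fix a sequence as in Proposition~\ref{prop:red}. We may assume that $\eps\ge a$ if $a_\infty=0$, and that $\eps\ge\kappa$ if $\kappa_\infty=0$. Let $\rho=\kappa_\infty/100$ if $\kappa_\infty>0$, and $\rho=1/100$ otherwise. Write
\[
\langle H\rangle=\kappa^{-n}\int_{S^n}\iint H\,d\xi\,d\eta\,de,
\]
the inner integral being over close pairs with $|\xi|,|\eta|\le\rho$.

\begin{proposition}\label{prop:adm}
The following estimates hold.
\begin{enumerate}
\item[(a)] $\big\langle(|\zeta|-h/4)_++a(|W_1|-\frac1{10})_+\big\rangle\lesssim h\,(\nu^2+o(N))$.
\item[(b)] $\int||x|-1|\,|f_j|=o(N)$ for each $j$.
\item[(c)] If $\kappa_\infty=0$, then $\|f_1-f_2\|_1\lesssim\kappa\sqrt N$ and $\int||x|-1|\,|f_1-f_2|=o(\kappa\sqrt N)$.
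\end{enumerate}
\end{proposition}

If $a_\infty,\kappa_\infty>0$, this is immediate from (ii), the left side of (a) being zero. Assume for the rest of \S\S5--6 that $h\to0$.

Let $\chi(z')=(4\rho^2-|z'|^2)_+^{2d}$. Define a radial $C^3$ function $\omega>0$ on $\{|z|\ge\frac18\}$ by requiring that $G_e(z'+se):=\chi(z')\omega(z'+se)\one_{s>0}$ satisfy $\int G_e\,de=1$. Abbreviate $\int^\sharp=\int_{S^n}de\int_{e^\perp}\chi(z')\,dz'$. For fixed $(e,z')$ put
\begin{align*}
Z(x)&=\int_{1/4}^\infty(\omega\one_{(A_2+x)\setminus A_3})(z'+se)\,ds,\\
Z'(x)&=\int_{1/4}^\infty(\omega\one_{A_3\setminus(A_2+x)})(z'+se)\,ds.
\end{align*}
The difference $Y=Z-Z'$ is linear in $(\one_{A_2},\one_{A_3})$. Since $\int^\sharp Z=\mu_1$, for any choice of sets $\Gamma=\Gamma(e,z')\subset A_1$ we have
\begin{equation}\label{eq:cal}
\cM=\int^\sharp\!\int_\Gamma Y+\int^\sharp\Big(\int_\Gamma Z'+\int_{A_1\setminus\Gamma}Z\Big).
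\end{equation}
For balls the last term vanishes if we take the lens $\Gamma^\bu=B_1\cap(z'+p_3^\bu e-B_2)$, whose measure is $t_3$. Let $\cR_0(e,\xi,\eta)$ be the integral of $\one_\Gamma Z'+\one_{A_1\setminus\Gamma}Z$ over the line $x=x'+te$. With $\psi$ defined by \eqref{eq:psi} for $F_2,F_3$,
\begin{equation}\label{eq:ZZ}
Z\gtrsim(t-p)_++\psi(t),\qquad Z'\gtrsim(p-t)_++\psi(t)\qquad(t\in X_1,\ t\ge-\tfrac18).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:adm} when $a_\infty=0<\kappa_\infty$]
Here $h\asymp a$ and $\cM^\bu\asymp a^{d+1}$. The quantities $p,u_2,u_3$ make sense for all $|x'|\le Ca$, and $Y^\bu$ has the sign and size of $t-p^\bu$. Take $\Gamma=A_1\cap\{t>p^\bu\}$. Put
\[
P_e=a^{-2}\iint_{|\xi|\le\rho}\chi(z')\cR_0\,dz'\,d\xi,\qquad P=\int P_e\,de.
\]
We have $\int^\sharp\int_\Gamma Y^\bu-\cM^\bu=\int_{A_1\sd B_1}|\mu_1^\bu-t_1|$. So \eqref{eq:cal} yields
\begin{equation}\label{eq:II}
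ca^{d+1}\Big(P+\int||x|-1||f_1|\Big)\le\cD-\int^\sharp\!\int_{\Gamma^\bu}(Y-Y^\bu)+\int^\sharp\!\int_{A_1\sd B_1}|Y-Y^\bu|.
\end{equation}
In the middle term on the right, $A_3$ contributes $t_3(|A_3|-|B_3|)=0$. Up to sign, $A_2$ contributes $\int\Phi(\one_{A_2}-\one_{B_2})$, where
\[
\Phi(y)=\int de\int_{B_1\setminus(B_3-y_0)}G_e(y+x)\,dx
\]
and $y_0$ is the highest point of $B_2\cap(y+\R e)$. The inner domain has measure $t_2$, lies in $B_1$, and rotates smoothly with $y_0$. Since $\int G_e\,de=1$, we get $|\nabla\Phi|\lesssim at_2$. As $\Phi$ is radial and $|A_2|=|B_2|$, the middle term is $O(a^{d+1}\eps\alpha)$.

Let $w_j(\cdot)=\int_{1/4}^\infty(\omega(\one_{A_j}-\one_{B_j}))(\cdot+se)\,ds$. Then $|w_j|+|u_j|\lesssim\eps$ for $j=2,3$, and $Y-Y^\bu=w_2(z'-x')-w_3(z')+O(\eps a)$. Let $\eps+\sqrt\alpha\le\theta\le\kappa^2/8$. Call $\xi$, with $|\xi|\le\rho$, \emph{regular} if $|X_1\sd X_1^\bu|\le\theta a/2$. The irregular $\xi$ have measure $O(\alpha/\theta)=o(1)$. For regular $\xi$, \eqref{eq:g} shows that $X_1$ fills at least half of each of $[p^\bu-\theta a,p^\bu]$ and $[p^\bu,p^\bu+\theta a]$. Using $Z\ge Y_+$, $Z'\ge Y_-$ and \eqref{eq:ZZ} on these intervals gives
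\begin{equation}\label{eq:reg}
|w_2-w_3|\lesssim\theta a+\frac{\cR_0}{\theta a},\qquad|u_2-u_3|\le\theta a+\frac{C\cR_0}{\theta a}.
\end{equation}
Let
\[
J(x')=\int\chi(z')\big(|w_2(z'-x')-w_3(z')|+|u_2(z'-x')-u_3(z')|\big)\,dz'.
\]
By \eqref{eq:reg}, $J(a\xi)\lesssim a(\theta+P_e/\theta)$ on nine tenths of the ball $|\xi|\le\rho$. The difference set of such a set contains a fixed ball. The triangle inequality and the smoothness of $\chi$ give
\[
J(x_1'-x_2'+x_3')\le J(x_1')+J(x_2')+J(x_3')+C\eps a.
\]
After boundedly many iterations, $J(x')\lesssim a(\theta+P_e/\theta)$ for \emph{every} $|x'|\le Ca$.

Take $\theta=\eps+\sqrt\alpha$. The last term in \eqref{eq:II} is then $O(a^{d+1}\alpha(\theta+P/\theta))$. Absorbing $P$ gives $P+\int||x|-1||f_1|=o(N)$, and (b) follows.

Now take $\theta=\kappa^2/8$. By \eqref{eq:reg}, regular $\xi$ contribute $O(hP)$ to (a). Let $m_e\lesssim\alpha$ be the measure of the irregular $\xi$. By the bound for $J$, they contribute $O(h\int m_e(1+P_e)\,de)$. This is $o(hN)$, because
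\[
\int m_e\,de\lesssim\iint\Big(\int|f_1|(\xi+se)\,ds\Big)^2d\xi\,de\lesssim\iint\frac{|f_1(x)f_1(y)|}{|x-y|^{d-1}}\lesssim\alpha^{1+1/d}.\qedhere
\]
\end{proof}

\section{Admissibility of slices near the borderline}

In this section $\kappa_\infty=0$. In Lemmas~\ref{lem:R}--\ref{lem:V} we assume that \emph{all three} $f_j$ are supported in $\Sigma_\eps$. We keep the balls $B_j$ and the numbers $r_j,t_j$ fixed, but allow $|A_1|$ and $|A_3|$ to differ from $|B_1|$ and $|B_3|$. Put $\alpha'=\|f_1\|_1+\|f_2\|_1$ and
\[
\cJ=\cM-\cM^\bu-t_1(|A_1|-|B_1|)+t_3(|A_3|-|B_3|).
\]

The lens $\Gamma^\bu$ consists of the top portion, of length $g_+^\bu$, of each slice of $B_1$. Let $\Gamma$ consist of the top portion of the same measure of each slice of $A_1$. For $0<m<p_1$ let $t(m)$ satisfy $|X_1\cap(t(m),\infty)|=m$, and put
\[
b(m)=t(m)-(p_1-m)=|(0,t(m))\setminus X_1|.
\]
Define $\cG=\int_0^{g_+^\bu}b(m)\,dm$, $\cR=\cR_0+\cG$, and $\varrho_j=\varrho(F_j/r_j)$. Finally, let
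\begin{align*}
P&=\kappa^{-n}h^{-2}\iiint\chi(z')\,\cR\,d\xi\,d\eta\,de,\\
\cV&=\kappa^{-n-2}\iiint_{g^\bu>0}\chi(z')\big(|W_1(\xi)-W_2(\eta)|^2+\varrho_1+\varrho_2\big)\,d\xi\,d\eta\,de.
\end{align*}

\begin{lemma}\label{lem:R}
For all pairs, $g\lesssim h+\cR/h$. For close pairs, $\Psi(\zeta/h)\lesssim\cR/h^2$ and $\varrho_1+\varrho_2\lesssim\eps\kappa^2\cR/h^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:ZZ}, and since $(p-t(m))_++b(m)\ge(m-g)_+$,
\[
\cR\gtrsim\int_0^{p_1-g_+^\bu}(t-p)_+\,dt+\int_0^{g_+^\bu}(m-g)_+\,dm.
\]
As $p=p_1-g$ and $p_1-g_+^\bu\ge h$, the first two assertions follow.

The function $b$ is nonincreasing and vanishes for $m>C\eps a$. So for close pairs $a^2\varrho_1=\int b\lesssim(\eps a/h)\cG$, which is the bound for $\varrho_1$.

If $m_0=|X_1\cap(p_1,\infty)|$, then $b\ge m_0$ on $(0,m_0)$. Hence $\sigma=C(\sqrt\cR+\cR/h)$ dominates $|F_1\sd F_1^\circ|$, as well as $|\zeta|$ and $(\int_X\psi)^{1/2}$, where $X=X_1\cap(0,\infty)$. Note that $F_2\sd F_2^\circ$ has diameter $O(\eps)$. We distinguish three cases, with $c$ a small constant.

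If $\sigma\le ch$, the second part of Lemma~\ref{lem:1d}, with $l=h/2$, gives $\varrho_2\lesssim(\eps/h)\sigma^2\lesssim\eps\cR/h$. If $ch<\sigma\le ca$, the first part, with $l=a/2$, gives $\varrho_2\lesssim\eps\sigma\lesssim\eps\cR/h$. If $\sigma>ca$, then $\cR\gtrsim ah$ and $\varrho_2\lesssim\eps^2\lesssim\eps\cR/(ah)$. Since $\kappa^2/h^2=1/(ah)$, each bound suffices.
\end{proof}

\begin{lemma}\label{lem:P}
$cP\le\cJ/\cM^\bu+C(\cV+\eps\alpha')$.
\end{lemma}

\begin{proof}
Subtract from \eqref{eq:cal} the same identity for balls. Since $|\Gamma|=t_3$, the contribution of $A_3$ to the first term is exactly $-t_3(|A_3|-|B_3|)$. Write $\omega(s)$ for $\omega(z'+se)$. The contribution of $A_2$ is $\int^\sharp\int(\cF-\cF^\bu)\,dx'$, where, with $\Gamma$ now denoting its slice at $x'$,
\[
\cF=\int_\Gamma\int_{F_2\cap(1/4-t,\infty)}\omega(s+t)\,ds\,dt.
\]
Let $k(s)=\int_{\Gamma^\bu}\omega(p_2^\bu+t+s)\,dt$, so that $|k'|\lesssim h$. Let $\tilde f_j(s)$ be the value of $f_j$ at height $s$ above the upper unit hemisphere, on the line through $\xi$ for $j=1$ and through $\eta$ for $j=2$. Here $|s|\le C\eps$. We claim that
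\begin{equation}\label{eq:F}
\cF-\cF^\bu-\sum_{j=1,2}r_j\int k\tilde f_j\ge c\,\cG-Cha\big(|W_1-W_2|^2+\varrho_1+\varrho_2\big).
\end{equation}

The left side is affine in $\tilde f_2$, with kernel $r_2[\int_\Gamma\omega(p_2^\bu+r_2s+t)\,dt-k(s)]$. The derivative of this kernel is $O(ha)$, because $r_2=1-a$ and $\Gamma,\Gamma^\bu$ have equal measure and lie within $O(a)$ of each other. So replacing $F_2$ by $F_2^\circ$ changes the left side by $O(ha\varrho_2)$. Next replace $F_1$ by $F_1^\circ$. This moves the point $t(m)$ of $\Gamma$ down by $b(m)$, so it lowers $\cF$ by at least $c\cG$. It changes $a\int k\tilde f_1$ by $O(ha\varrho_1)$. After both replacements the left side is
\[
K(aW_1+(1-a)W_2)-aK(W_1)-(1-a)K(W_2),\qquad K(w)=\int_0^wk,
\]
which is $O(ha|W_1-W_2|^2)$. This proves \eqref{eq:F}. After integration, its error term is $O(\cM^\bu\cV)$.

It remains to integrate the linear terms. By Fubini's theorem they become $\int\Phi_j(x/r_j)(\one_{A_j}-\one_{B_j})(x)\,dx$, where
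\[
\Phi_j(x)=\int de\int_{L_j(v)}G_e(z+se)\,dz,\qquad L_j(v)=(B_{3-j}+r_jv)\setminus B_3,
\]
and $x=v+se$ with $|v|=1$, $v\cdot e>0$. The function $\Phi_j$ is radial. It equals $|L_j(v)|=t_j$ on the unit sphere, where $s=0$ for every $e$.

The set $L_j(v)$ rotates with $v$ and is symmetric about the axis $\R v$. On it $|z-v|^2+|(z-v)\cdot v|\lesssim h/r_j$. Expand $G_e(x+(z-v))$ to second order about $x$. The constant term contributes $t_j\int G_e(x)\,de=t_j$. The linear terms transverse to $v$ integrate to zero. The remaining terms are $O(t_jh/r_j)$ in $C^1$ as functions of $x$, since $G_e\in C^3$. Hence $\Phi_j=t_j+O(\eps t_jh/r_j)$ on $\Sigma_\eps$. As $t_jhr_j^n\asymp\cM^\bu$, the linear terms total $t_1(|A_1|-|B_1|)+O(\cM^\bu\eps\alpha')$.
\end{proof}

\begin{lemma}\label{lem:V}
For every sufficiently small fixed $\theta>0$, far enough along the sequence, $\cV\le C\theta P+C_\theta(\nu^2+\eps\alpha')$.
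\end{lemma}

\begin{proof}
We may assume that $\eps\le\theta^2$. Fix $e$ and a cube $Q\subset e^\perp$ of side $\ell\in[C\kappa,\theta]$, with $3Q\subset\{|\xi|\le2\rho\}$. Put
\[
S(\xi)=\kappa^{-n}h^{-2}\int_{3Q}\cR\,d\eta,\qquad P_Q=\int_{3Q}S,
\]
and let $v=(W_1-\bar W_2)/\kappa$ and $v_0=v-\avg_Qv$. By Lemmas~\ref{lem:fe} and \ref{lem:R} and Poincar\'e's inequality,
\begin{equation}\label{eq:v1}
\int_Q\Psi(v_0)\lesssim(\ell+\kappa)P_Q\lesssim\theta P_Q.
\end{equation}

To control large values of $v_0$, we show that for every cube $Q'\subset Q$,
\begin{equation}\label{eq:var}
\avg_{Q'}|v-\avg_{Q'}v|^2\lesssim\theta^2\avg_{Q'}(1+S).
\end{equation}
By \eqref{eq:g} and Lemma~\ref{lem:R}, $\zeta\le a|\xi-\eta|^2+C(h+\cR/h)$ for all pairs, and $\zeta\ge-C(h+\cR/h)$ for close pairs. Mollify in $\eta$, and denote by $\tilde W_3$ the resulting average of $W_3$. For all $\xi,\eta\in Q$ we get
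\begin{align*}
\tilde W_3(a\xi+(1-a)\eta)&\ge aW_1(\xi)+(1-a)\bar W_2(\eta)-2a|\xi-\eta|^2-Ch(1+S(\xi)),\\
\tilde W_3(\xi)&\le aW_1(\xi)+(1-a)\bar W_2(\xi)+Ch(1+S(\xi)).
\end{align*}
Let $\xi_0$ be the center of $Q'$, and define
\[
\cL(W)=\theta^2\log\int_{Q'}\exp\big(\theta^{-2}(W-6|\xi-\xi_0|^2)\big)\,d\xi.
\]
The Pr\'ekopa--Leindler inequality states that $\int H\ge(\int F)^a(\int G)^{1-a}$ whenever $H(a\xi+(1-a)\eta)\ge F(\xi)^aG(\eta)^{1-a}$ for all $\xi,\eta$. Since $6(1-a)\ge2$, the first inequality above gives
\[
\cL(\tilde W_3)\ge a\,\cL\big(W_1-C\kappa^2(1+S)\big)+(1-a)\cL(\bar W_2).
\]
If $\|W\|_\infty\lesssim\theta^2$, the integrand defining $\cL(W)$ is $\asymp1$. Jensen's inequality then gives $\cL(W-U)\ge\cL(W)-C\avg_{Q'}U$ for every $U\ge0$. Use this twice, together with the upper bound for $\tilde W_3$, to get
\[
a\cL(W_1)+(1-a)\cL(\bar W_2)-\cL(aW_1+(1-a)\bar W_2)\lesssim h\avg_{Q'}(1+S).
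\]
Along the segment from $\bar W_2$ to $W_1$, the second derivative of $\cL$ is $\theta^{-2}$ times the variance of $\kappa v$ for a probability measure comparable to the uniform one. So the left side is $\gtrsim a\kappa^2\theta^{-2}\avg_{Q'}|v-\avg_{Q'}v|^2$. This proves \eqref{eq:var}.

Consider the maximal dyadic subcubes $Q'$ of $Q$ with $\avg_{Q'}v_0^2>1$. Off their union, $v_0^2=\Psi(v_0)$ almost everywhere. On each of them $|\avg_{Q'}v_0|\le2^{n/2}$, so $(\avg_{Q'}v_0)^2\lesssim\avg_{Q'}\Psi(v_0)$. By \eqref{eq:var},
\[
\avg_{Q'}v_0^2\le C\avg_{Q'}(\Psi(v_0)+\theta^2S)+C\theta^2.
\]
The last term can be absorbed on the left. Summing, and using \eqref{eq:v1}, gives $\int_Qv_0^2\lesssim\theta P_Q$.

Let $\varphi_Q$ be a smooth probability density adapted to $Q$. By the definition of $\nu$,
\[
\kappa\Big|\int v\varphi_Q\Big|\le\Big|\int(W_1-W_2)\varphi_Q\Big|+\Big|\int W_2(\varphi_Q-\varphi_Q*\varphi_\kappa)\Big|\lesssim\kappa\ell^{-n-1}(\nu+\alpha').
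\]
Since $\alpha'\lesssim\eps$, it follows that $\int_Qv^2\lesssim\theta P_Q+\ell^{-n-2}(\nu^2+\eps\alpha')$.

Next, $|W_2|\lesssim\eps$ and $\int_{3Q}W_2^2\lesssim\eps\alpha'$. We have the pointwise bounds
\begin{gather*}
\kappa^{-2}|W_2-\bar W_2|^2\lesssim\eps\Psi(\kappa^{-2}(W_2-\bar W_2)),\\
|\bar W_2||\nabla^2\bar W_2|\lesssim\theta\Psi(\nabla^2\bar W_2)+\theta^{-1}\bar W_2^2.
\end{gather*}
Integration by parts with a cutoff, and Lemmas~\ref{lem:fe} and \ref{lem:R}, now give
\[
\int_{2Q}|\nabla\bar W_2|^2+\kappa^{-2}\big(|W_2-\bar W_2|^2+\varrho_1+\varrho_2\big)\lesssim\theta P_Q+(\theta^{-1}+\ell^{-2})\eps\alpha'.
\]
By \eqref{eq:g}, $g^\bu>0$ implies $|\xi-\eta|\le3\kappa$. Write
\[
W_1(\xi)-W_2(\eta)=\kappa v(\xi)+\big(\bar W_2(\xi)-\bar W_2(\eta)\big)+(\bar W_2-W_2)(\eta).
\]
We conclude that
\begin{multline*}
\kappa^{-n-2}\iint_{z'\in\frac12Q,\ g^\bu>0}\big(|W_1(\xi)-W_2(\eta)|^2+\varrho_1+\varrho_2\big)\\
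\le C\theta P_Q+C_\theta\ell^{-n-2}(\nu^2+\eps\alpha').
\end{multline*}

Cover $\{|z'|\le2\rho-C\kappa\}$ by cubes $\frac12Q$ of Whitney type, with $\ell$ a small multiple of $\min(\theta,\dist(Q,\{|z'|=2\rho\}))$ and with the cubes $3Q$ having bounded overlap. On $3Q$, $\chi$ is comparable to a constant $\chi_Q\le C_\theta\ell^{2n+2}$. Multiply by $\chi_Q$, sum, and integrate in $e$. The uncovered layer contributes $O(\kappa^{2d-2}\eps\alpha')$ to $\cV$.
\end{proof}

Lemmas~\ref{lem:P} and \ref{lem:V} together give
\begin{equation}\label{eq:garding}
c(P+\cV)\le\cJ/\cM^\bu+C(\nu^2+\eps\alpha').
\end{equation}
We return to the sequence of Proposition~\ref{prop:red}. If $a_\infty=0$, then $A_1$ may have holes far from $\partial B_1$, and these must be filled before \eqref{eq:garding} can be used.

\begin{lemma}\label{lem:fill}
Let $a_\infty=\kappa_\infty=0$, and fix $0<\theta<\frac14$. Put $H=(1-2\theta)B_1\setminus A_1$ and $H'=(1-\theta)B_1\setminus A_1$. There is a set $K\subset A_2+B_1$, disjoint from $A_3$, such that
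\[
t_3|K|\le o(1)\,t_1|H'|,\qquad\cM(A_1\cup H,A_2,A_3\cup K)\le\cM+o(1)\,t_1|H'|.
\]
\end{lemma}

\begin{proof}
By (iii), and since $t_3+|A_1\sd B_1|=o(a^d)$,
\begin{equation}\label{eq:dens}
|(y+B_1)\setminus A_3|+|(z+B_1)\cap A_2|=o(a^d)\qquad(y\in A_2,\ z\notin A_3).
\end{equation}
Let $U_s=\{y:\dist(y,\R^d\setminus A_3)>sa\}$. We first show that $|A_2\setminus U_s|=o(a)$ for fixed $s<1$. The mean of $\mu_1$ on $A_1$ is $o(a)$, so there is $x$ with $|x|=o(a)$ and $\mu_1(x)\le a$. Then $|A_3\setminus(A_2+x)|\lesssim a$. Tile $\R^d$ by cubes of diameter $(1-s)a/2$. If a cube $Q$ meets $A_2\setminus U_s$, then \eqref{eq:dens} shows that $A_2$ has density $o(1)$ in $Q$, while $A_3\setminus(A_2+x)$ has density $1-o(1)$ in $Q+x$. Summing over these cubes proves the assertion.

Write $r(U)$ for the radius of the ball of measure $|U|$. The Brunn--Minkowski inequality gives $r(U_{1-\theta})\ge r(U_s)+(s-1+\theta)a$ for $s>1-\theta$. Letting $s\to1$ slowly, $r(U_{1-\theta})\ge r_2+\theta a-o(a)$.

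Let $X=A_2\setminus U_{1-2\theta}$, and let $y_1,\dots,y_J$ be a maximal $2a$--separated subset of $X$. The union $U=U_{1-\theta}\cup\bigcup_i(y_i+\theta B_1)$ is disjoint, and $U+(1-\theta)B_1\subset A_3\cup\bigcup_i(y_i+B_1)$. By Brunn--Minkowski and \eqref{eq:dens},
\[
r_2+a-o(a)+cJ\theta^da^d\le r_3+o(Ja^d).
\]
Hence $J=o(a^{1-d})=o(t_1/t_3)$.

Partition $X$ into $O_\theta(J)$ pieces $X'$ of diameter at most $\theta a$. Let $C_2t_3$ be the bound for $\mu_3$ in (iii). For each piece with $|X'|>2C_2t_3$, put $(X'+(1-2\theta)B_1)\setminus A_3$ into $K$. Any $z$ in this set has $z-X'\subset(1-\theta)B_1$ and $|(z-X')\cap A_1|\le|X'|/2$. So $\one_{H'}*\one_{X'}(z)\ge|X'|/2$, and the set has measure at most $2|H'|$. This bounds $|K|$.

Any new pair counted by $\cM$ lies in $H\times X'$ for one of the remaining pieces. Such pairs have total measure $O_\theta(Jt_3|H|)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:adm} when $\kappa_\infty=0$]
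If $a_\infty=0$, let $\theta\to0$ in Lemma~\ref{lem:fill} so slowly that $\eps=o(\theta)$ and the factors $o(1)$ there are $o(\theta)$. If $a_\infty>0$, let $H=H'=K=\emptyset$ and $\theta=\eps$. Define $\beta=|H|/(a^d\kappa^2)$ and $\beta'=|H'|/(a^d\kappa^2)$.

Apply \eqref{eq:garding}, with $C\theta$ in place of $\eps$, to $(A_1\cup H,A_2,A_3\cup K)$. For this triple $\cJ/\cM^\bu\le\delta-c\beta+o(\theta)\beta'$. Filling $H$ does not increase $\alpha'$. It increases $\nu$ by at most $\kappa\beta$, and $\kappa^2\beta^2\le\alpha\beta$. Therefore
\[
P+\cV+\beta\lesssim\nu^2+o(N)+o(\theta)\beta'.
\]
Since $|W_2|\lesssim\eps=o(\theta)$, \eqref{eq:moment} shows that on each of our half-lines the set $(H'\setminus H)/a$ has length $\lesssim\theta^{-1}(\varrho_1+|W_1-W_2|^2)$. Averaging gives $\beta'\le\beta+C\cV/\theta$. Hence
\begin{equation}\label{eq:final6}
P+\cV+\beta+\theta\beta'\lesssim\nu^2+o(N).
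\end{equation}

For the filled triple, (a) follows from $(|\zeta|-h/4)_+\lesssim h\Psi(\zeta/h)$, and (b) is clear. For (c), the integral of $|f_1-f_2|$ over the half-line through $\xi$ is at most $|W_1(\xi)-W_2(\xi)|+2\sqrt{\varrho_1}+2\sqrt{\varrho_2}$. Write
\[
W_1(\xi)-W_2(\xi)=[W_1(\xi)-W_2(\eta)]-[W_1(\xi')-W_2(\eta)]+[W_1(\xi')-W_2(\xi)]
\]
and average over $\xi',\eta$ within $\kappa/4$ of $\xi$. This gives $\|f_1-f_2\|_1\lesssim\kappa\sqrt\cV$, and (c) follows.

Undoing the filling changes $f_1$ by $\kappa^2\beta$ in $L^1$. It changes the left side of (a) by $O(a\kappa^2\beta+|K|)=O(h(\beta+\theta\beta'))$. By \eqref{eq:final6}, all three conclusions persist.
\end{proof}

\section{Structure of near-extremizers}

All cases are now treated together. A check mark indicates that $e$ is replaced by $-e$. Let $\cD_1\ge0$ be the one-dimensional deficit of $(X_1,X_2,X_3)$. The integral $\iint\cD_1\,dx'\,dy'$ over all lines is the decrease of $\cM$ under Steiner symmetrization, so it is at most $\cD$. Thus $\langle\cD_1\rangle\lesssim\delta h^2$.

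Let $\sigma$ be $\sqrt{\cD_1}$ plus the integrands in Proposition~\ref{prop:adm}(a) for $e$ and for $-e$. Then
\begin{equation}\label{eq:sigma}
\langle\sigma\rangle\lesssim h(\nu^2+o(N)).
\end{equation}

\begin{lemma}\label{lem:slices}
For close pairs, $|\zeta-\check\zeta|\lesssim\sigma$, and $|X_j\sd[-\check p_j,p_j]|\lesssim r_j\sigma/h$ for each $j$.
\end{lemma}

\begin{proof}
Both bounds are trivial if $\sigma\ge ch$. Otherwise $g,\check g\in[0.4h,1.4h]$ and $p_1,\check p_1\ge0.85a$. The interval $I=[-\check p_1,p_1]+\frac12(\check g-g)$ has length $|X_1|$ and center $\frac12(p-\check p)$. It contains $0$, and it contains $p$ and $-\check p$ at distance at least $h/5$ from its ends.

Put $\Upsilon(t)=(t-p)_++(-t-\check p)_+$. By (ii) and \eqref{eq:psi}, for $t\in X_1$,
\[
|(X_2+t)\setminus X_3|=\Upsilon(t)+\psi(t)+\check\psi(-t).
\]
The intervals $I$, $[-\check p_2,p_2]$, $[-\check p_3,p_3]$ have compatible centers, so the value of $\cM$ for the symmetrized slices is $\int_I\Upsilon$. The function $\Upsilon$ is convex, takes equal values at the ends of $I$, and has slope $\pm1$ outside $I$. Consequently
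\[
\cD_1\ge\int_{X_1}\big(\psi(t)+\check\psi(-t)\big)\,dt+\int_{X_1\setminus I}\dist(t,I)\,dt.
\]
Hence $|X_1\sd I|\le4\sigma$. Comparing the positive parts of $X_1$ and $I$ gives $|\zeta-\check\zeta|=|g-\check g|\le8\sigma$, and also the assertion for $j=1$. For $j=2,3$ apply Lemma~\ref{lem:1d} at each end, with $l=h/5$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main}]
We show that the sequence of Proposition~\ref{prop:red} satisfies $N=o(N)$, which is absurd.

Let $\gamma_j(e,\xi)=\int\operatorname{sgn}(s)f_j(\xi+se)\,ds$. Then $\gamma_j=W_j-\check W_j$ for $j=1,2$, and $r_3\gamma_3(e,z'/r_3)=(W_3-\check W_3)(z')$. Apply the $L^1$ form of Lemma~\ref{lem:fe} to these differences on $U=\{|\xi|\le\rho/2\}$, and then Poincar\'e's inequality. By Lemma~\ref{lem:slices} and \eqref{eq:sigma}, there are affine functions $\lambda_e$ and constants $c_e$ with
\begin{equation}\label{eq:gamma}
\int\Big(\|\gamma_2-\lambda_e\|_{L^1(U)}+\kappa^{-1}\|\gamma_1-\gamma_2-c_e\|_{L^1(U)}\Big)de\lesssim\nu^2+o(N).
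\end{equation}

We first show that $\nu^2=o(N)$. If $\kappa_\infty>0$, this holds because $\nu\lesssim\alpha$. Otherwise, by Proposition~\ref{prop:adm}(c), $(f_1-f_2)/(\kappa\sqrt N)$ converges weakly along a subsequence to a measure $w$ on $S^n$. The right side of \eqref{eq:gamma} is $o(\sqrt N)$, so $w$ satisfies the hypothesis of Lemma~\ref{lem:rigid} with $k=0$. By (iv), $w=0$. The supports are uniformly bounded, so weak convergence implies convergence in $\|\cdot\|_*$. Thus $\nu=o(\sqrt N)$.

The right side of \eqref{eq:gamma} is therefore $o(N)$, and $\langle\sigma\rangle=o(hN)$. By Proposition~\ref{prop:adm}(b), we may assume that $f_j/N$ converges weakly to a measure $w_j$ on $S^n$. Lemma~\ref{lem:rigid} with $k=1$, together with (iv), gives $w_2=0$. Hence $\lambda_e=o(N)$ for almost every $e$. Lemma~\ref{lem:rigid} with $k=0$ now gives $w_1=0$, and so $c_e=o(N)$ for almost every $e$. Since $\|\gamma_j\|_1\le N$, dominated convergence yields
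\begin{equation}\label{eq:gamma0}
\iint_{|\xi|\le\rho/2}|\gamma_j|\,d\xi\,de=o(N)
\end{equation}
for $j=1,2$. By \eqref{eq:zeta} and Lemma~\ref{lem:slices}, the same holds for $j=3$ with $\rho/4$ in place of $\rho/2$.

By Lemma~\ref{lem:slices} and \eqref{eq:gamma0}, the slices of $A_j/r_j$ by lines within $\rho/4$ of the origin differ from centered intervals by $o(N)$ in the mean. In particular $|f_j(x)-f_j(R_ex)|$ has integral $o(N)$ over the set of $(x,e)$ with $\dist(x,\R e)\le\rho/4$. For $|x|\le C$, as $e$ ranges over this set, $R_ex$ covers a spherical cap about $-x$ of fixed aperture, with density bounded below. By chaining boundedly many such caps, $f_j$ is within $o(N)$ in $L^1$ of its spherical average $\bar f_j$.

The function $f_j$ is nonnegative outside $\bb$ and nonpositive inside, and has integral zero. So the positive and negative parts of $\bar f_j$ each have mass $\frac12\|f_j\|_1$. By Proposition~\ref{prop:adm}(b), each has integral at least $c\|f_j\|_1-o(N)$ over every line within $\rho/4$ of the origin. But on a line where the slice of $A_j/r_j$ is a centered interval, one of the two parts of $f_j$ vanishes. Averaging over lines gives $\|f_j\|_1=o(N)$. Thus $N=\alpha+\nu^2=o(N)$.
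\end{proof}

\section{Optimality and consequences}

\begin{proof}[Proof of the converse in Theorem~\ref{main}]
Fix the radii, let $e$ be the last coordinate vector, and put
\[
A_j=\{x+sr_j^{-1}x_1^2e:x\in B_j\}.
\]
To first order in $s$, the normal displacement of $A_j/r_j$ is $sx_1^2x_d$. That of a nearby ellipsoid is a polynomial of degree $\le2$, whereas $x_1^2x_d$ has a nonzero harmonic component of degree $3$. So $\cA\asymp s$ for small $s>0$.

The slices parallel to $e$ are those of the balls, translated so that their centers fail to be compatible by
\[
m=s\big(a(1-a)(\xi_1-\eta_1)^2-h(z_1')^2/r_3\big).
\]
Their deficit is $O(m^2)$. If their lengths are not admissible, it vanishes for all sufficiently small $s$. Admissibility implies that the sum of the top points of the first two slices has norm at least $r_3$, which forces $a(1-a)|\xi-\eta|^2\le2h$. By dominated convergence,
\[
\limsup_{s\to0}s^{-2}\cD\lesssim h^2(a\kappa)^n\asymp\cM^\bu.\qedhere
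\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tau}]
We have $\cT(\bE^\bu)\asymp a^d$ and $h\ge\tau/2$. Hence
\[
\cM^\bu/\cT(\bE^\bu)\asymp h^{(d+3)/2}a^{-(d+1)/2}\gtrsim\tau^{(d+3)/2},
\]
and \eqref{eq:main} gives the bound. The preceding examples, with $a=\frac12$ and $h=\tau r_3$, show that it is optimal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:petty}]
Take $A_2=A_3=E$, and let $A_1$ be the dilate of $\Pi^\circ E$ of measure $m$. Since $|(E+x)\setminus E|\le\frac12\int_{\partial^*E}|x\cdot\mathbf n|$,
\[
\cM\le\tfrac d{d+1}\,m^{1+1/d}\,|\Pi^\circ E|^{-1/d}.
\]
For $E=\bb$ the two sides are asymptotic as $m\to0$. Insert these facts into $\cM\ge(1+c_d\cA^2)\cM^\bu$, and let $m\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} S. Bobkov and M. Ledoux, \emph{From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities}, Geom. Funct. Anal. 10 (2000).
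\bibitem{Bo} K. J. B\"or\"oczky, \emph{Stronger versions of the Orlicz-Petty projection inequality}, arXiv:1105.3251.
\bibitem{BLL} H. J. Brascamp, E. H. Lieb and J. M. Luttinger, \emph{A general rearrangement inequality for multiple integrals}, J. Funct. Anal. 17 (1974).
\bibitem{Bu} A. Burchard, \emph{Cases of equality in the Riesz rearrangement inequality}, Ann. of Math. 143 (1996).
\bibitem{CM} E. Carlen and F. Maggi, \emph{Stability for the Brunn-Minkowski and Riesz rearrangement inequalities, with applications to Gaussian concentration and finite range non-local isoperimetry}, arXiv:1507.03454.
\bibitem{C1} M. Christ, \emph{Near equality in the Riesz-Sobolev inequality}, arXiv:1309.5856.
\bibitem{C2} M. Christ, \emph{Near equality in the Riesz-Sobolev inequality in higher dimensions}, arXiv:1506.00157.
\bibitem{C3} M. Christ, \emph{A sharpened Riesz-Sobolev inequality}, arXiv:1706.02007.
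\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{A note on a theorem of M. Christ}, preprint, 2019.
\bibitem{FMP} N. Fusco, F. Maggi and A. Pratelli, \emph{The sharp quantitative isoperimetric inequality}, Ann. of Math. 168 (2008).
\end{thebibliography}

\end{document}
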